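# Buch's conjecture on quiver coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buch conjectured that the quiver coefficients of an invariant subvariety in the representation space of an acyclic quiver (a) are finite in number, (b) are nonnegative in lowest degree, and (c) alternate in sign when the subvariety has rational singularities. We settle all three parts. Part (b) is true. Part (c) is true in characteristic zero and false in every positive characteristic, although it always holds for Dynkin quivers. Part (a) is false as stated, but it holds with a sharp degree bound for Du Bois singularities in characteristic zero.

## 1. Introduction

Let $k$ be an algebraically closed field. Let $Q$ be a quiver without oriented cycles, with vertices $1,\dots,n$ numbered so that $j<i$ for every arrow $j\to i$. Fix spaces $E_i=k^{e_i}$ and put
$$M_i=\bigoplus_{j\to i}E_j,\qquad m_i=\dim M_i,\qquad V=\bigoplus_i\operatorname{Hom}(M_i,E_i),\qquad \mathbb G=\prod_i GL(E_i).$$
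Sums over $j\to i$ have one term for each arrow. A *quiver cycle* is a $\mathbb G$-stable irreducible closed subvariety $\Omega\subseteq V$. Buch [Bu4] showed that its class in $K_{\mathbb G}(V)=R(\mathbb G)$ has a unique, possibly infinite, expansion
$$[\mathcal O_\Omega]=\sum_\mu c_\mu(\Omega)\,G_{\mu_1}(E_1-M_1)\cdots G_{\mu_n}(E_n-M_n). \tag{1}$$
Here $G_\lambda$ is a stable Grothendieck polynomial, and $\mu=(\mu_1,\dots,\mu_n)$ runs over sequences of partitions with $\ell(\mu_i)\le e_i$. Write $|\mu|=\sum|\mu_i|$ and $c=\operatorname{codim}\Omega$. The *quiver coefficients* $c_\mu(\Omega)$ vanish for $|\mu|<c$. Those with $|\mu|=c$ expand the cohomology class of $\Omega$ in the products $\prod_i s_{\mu_i}(E_i-M_i)$ of Schur functions.

**Conjecture** (Buch [Bu4, Conjecture 1.1]). For every quiver cycle $\Omega$:

- **(a)** only finitely many $c_\mu(\Omega)$ are nonzero;
- **(b)** $c_\mu(\Omega)\ge0$ when $|\mu|=c$;
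- **(c)** if $\Omega$ has rational singularities, then $(-1)^{|\mu|-c}c_\mu(\Omega)\ge0$ for all $\mu$.

We say that $\Omega$ has rational singularities if it is normal and has a resolution $f:Y\to\Omega$ with $R^jf_*\mathcal O_Y=R^jf_*\omega_Y=0$ for $j>0$.

### Previous results

For equioriented quivers of type A, the coefficients were introduced by Buch and Fulton [BF] and by Buch [Bu2], who proved finiteness. In that case (b) is due to Knutson, Miller and Shimozono [KMS], and (c) to Buch [Bu3] and Miller [Mi]; see also [BuSY]. Buch [Bu4] proved the whole conjecture in type $A_3$. He also proved (a) for Dynkin quivers when $\Omega$ has rational singularities.

For type A with arbitrary orientation there are positive formulas in terms of other polynomials [BR, KKR], and for Dynkin quivers there are iterated residue formulas [Ri, Al]. These do not give the signs in (1); see [Ri, §8]. To my knowledge, (b) and (c) were open even for type A with arbitrary orientation.

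### New results

**Theorem A.** *Let $\Omega$ be a quiver cycle of codimension $c$ for any acyclic quiver.*

1. *In every characteristic, $c_\mu(\Omega)\ge0$ when $|\mu|=c$.*
2. *In characteristic zero, if $\Omega$ has rational singularities, then $(-1)^{|\mu|-c}c_\mu(\Omega)\ge0$ for all $\mu$.*
3. *In characteristic zero, if $\Omega$ has Du Bois singularities (for example, rational singularities), then $c_\mu(\Omega)=0$ whenever $|\mu|>\dim V$. This bound is attained by $\Omega=\{0\}$.*
4. *If $Q$ is Dynkin and $\Omega$ has rational singularities, the conclusions of parts 2 and 3 hold in every characteristic.*

Orbit closures have rational singularities in type A, and in type D in characteristic zero [BZ1, BZ2]. So the full conjecture holds in these cases, for every orientation.

**Theorem B.**

1. *Part (a) fails for a normal hypersurface in every characteristic. Over $\mathbb C$ it also fails for an orbit closure.*
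2. *For every prime $p$, part (c) fails in characteristic $p$ for a complete intersection of codimension two with rational singularities.*

### The method

A basis related to (1) appears in work of Chen and Kalashnikov [CK]. They study two-step flag varieties through a recursively defined "Remmel–Whitney basis" $w_{\alpha,\beta}$. They show that it behaves exactly like the product basis $s_\alpha\otimes s_\beta$, and that Schubert classes expand positively in it. Their recursion is solved by $w_{\alpha,\beta}=s_\alpha(x)s_\beta(y-x)$, which is Buch's basis for the quiver $1\to2$.

We construct a geometric analogue of the substitution $w\mapsto s$, for every acyclic quiver and in K-theory. It is induced by a birational correspondence between a quiver flag variety and a product of Grassmannians. This correspondence moves freely enough to be put in general position with respect to any subvariety. Quiver coefficients then become Schubert coefficients, whose signs are controlled by the theorems of Kleiman and Brion.

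## 2. Grothendieck polynomials

Pushforwards of K-theory classes are always derived. We write $\lambda_{-1}(A)=\sum_j(-1)^j[\Lambda^jA]$, and $\nu'$ for the conjugate of a partition $\nu$.

If a bundle or representation $A$ splits formally into lines $A_j$, then $G_\nu(A)$ is a symmetric polynomial in the elements $1-[A_j]^{-1}$. It vanishes if $\ell(\nu)>\operatorname{rank}A$. For $A=E_i$ we call these elements $x_{ij}$. Equation (1) is an identity in $\mathbb Z[[x_{ij}]]$ whose $\mu$-th term has order at least $|\mu|$. Every element of $R(\mathbb G)$ has a unique expansion of this form.

We use the following facts from [Bu1], [Bu2] and [Bu4, §§2–3].

**(G1)** There are integers $d^\nu_{\sigma\tau}$ such that
$$G_\nu(A-B)=\sum_{\sigma,\tau\subseteq\nu}d^\nu_{\sigma\tau}\,G_\sigma(A)\,G_{\tau'}(B^\vee).$$
This depends only on $[A]-[B]$ modulo trivial bundles, and $G_\nu(-B)=G_{\nu'}(B^\vee)$.

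**(G2)** If $A$ and $B$ have ranks $e$ and $r$, and $\ell(\nu)\le e$, then
$$G_{(r^e)+\nu}(A-B)=\lambda_{-1}(B\otimes A^\vee)\,G_\nu(A).$$

**(G3)** Let $\mathcal E$ be the universal bundle on the Grassmannian of rank $e$ quotients of $k^{e+r}$. For $\nu\subseteq(r^e)$, the class $G_\nu(\mathcal E)$ is that of the structure sheaf of the Schubert variety of codimension $|\nu|$ indexed by $\nu$.

For ranks $e$ and $r$, put $\xi_\tau=\sum_\sigma d^{(r^e)}_{\sigma\tau}G_\sigma$. Then (G1) and (G2) give
$$\lambda_{-1}(B\otimes A^\vee)=\sum_{\tau\subseteq(r^e)}\xi_\tau(A)\,G_{\tau'}(B^\vee). \tag{2}$$

## 3. From quiver flag varieties to products of Grassmannians

Choose $N=(N_1,\dots,N_n)\in\mathbb N^n$. Put $d_i=m_i+N_i$ and $r_i=d_i-e_i$, and assume all $r_i\ge0$. We write $\mu\subseteq R$ if $\mu_i\subseteq(r_i^{e_i})$ for all $i$.

The *quiver flag variety* $F=F(N)$ (see [Cr]) is the top of a tower
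$$F=F_n\to F_{n-1}\to\dots\to F_0=\mathrm{pt}.$$
Here $F_i\to F_{i-1}$ is the Grassmann bundle of rank $e_i$ quotients of
$$\mathcal H_i=\mathcal M_i\oplus\mathcal O^{N_i},\qquad \mathcal M_i=\bigoplus_{j\to i}\mathcal E_j,$$
with universal sequence $0\to\mathcal S_i\to\mathcal H_i\to\mathcal E_i\to0$. For $\mu$ with $\ell(\mu_i)\le e_i$, set
$$w_\mu=\prod_iG_{\mu_i}(\mathcal E_i-\mathcal M_i)=\prod_iG_{\mu_i'}(\mathcal S_i^\vee)\in K(F).$$
Since $\mathcal S_i$ has rank $r_i$, we have $w_\mu=0$ unless $\mu\subseteq R$.

Let $P$ be the product over $i$ of the Grassmannians of rank $e_i$ quotients of $k^{d_i}$. Write its universal sequences as $0\to\mathcal S_i'\to\mathcal O^{d_i}\to\mathcal E_i'\to0$. Its Schubert varieties $X^\mu$, for $\mu\subseteq R$, have codimension $|\mu|$ and classes
$$[\mathcal O_{X^\mu}]=\prod_iG_{\mu_i}(\mathcal E_i')=\prod_iG_{\mu_i'}\big((\mathcal S_i')^\vee\big).$$

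On $F\times P$ consider the bundle $\mathcal B=\bigoplus_i\operatorname{Hom}(\mathcal S_i',\mathcal E_i)$. Its rank is $\sum e_ir_i=\dim F=\dim P$. Define
$$\Phi:K(F)\to K(P),\qquad \Phi(\beta)=\mathrm{pr}_{P*}\big(\mathrm{pr}_F^*\beta\cdot\lambda_{-1}(\mathcal B^\vee)\big).$$

**Lemma 1.** *The $w_\mu$ with $\mu\subseteq R$ form a basis of $K(F)$, and $\Phi(w_\mu)=[\mathcal O_{X^\mu}]$.*

*Proof.* Let $\pi:F_i\to F_{i-1}$ be the projection. The diagonal of $F_i\times_{F_{i-1}}F_i$ is the zero scheme of the natural map from $\mathcal S_i$ on the second factor to $\mathcal E_i$ on the first. Its Koszul resolution, identity (2) and flat base change give
$$\beta=\sum_{\tau\subseteq(r_i^{e_i})}\pi^*\pi_*\big(\beta\,\xi_\tau(\mathcal E_i)\big)\cdot G_{\tau'}(\mathcal S_i^\vee)\qquad\text{for all }\beta\in K(F_i).$$
Thus the $\binom{d_i}{e_i}$ classes $G_{\tau'}(\mathcal S_i^\vee)$ generate $K(F_i)$ over $K(F_{i-1})$. This module is free of rank $\binom{d_i}{e_i}$, so they are a basis. This proves the first claim. Taking $\beta=G_{\nu'}(\mathcal S_i^\vee)$ gives
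$$\pi_*\big(G_{\nu'}(\mathcal S_i^\vee)\,\xi_\tau(\mathcal E_i)\big)=\delta_{\nu\tau}.$$

The bundles with index less than $i$ are pulled back from $F_{i-1}$. Pushing down the tower therefore yields
$$\chi\Big(F,\;w_\mu\prod_i\xi_{\tau_i}(\mathcal E_i)\Big)=\delta_{\mu\tau}\qquad(\mu,\tau\subseteq R).$$
By (2), $\Phi(\beta)=\sum_{\tau\subseteq R}\chi\big(F,\beta\prod_i\xi_{\tau_i}(\mathcal E_i)\big)[\mathcal O_{X^\tau}]$. The second claim follows. ∎

We now construct sections of $\mathcal B$. Define vector spaces recursively by
$$L_i=\Big(\bigoplus_{j\to i}L_j\Big)\oplus k^{N_i}.$$
Define surjections $\eta_i:L_i\otimes\mathcal O\to\mathcal H_i$ and $\varepsilon_i:L_i\otimes\mathcal O\to\mathcal E_i$ recursively as follows. The map $\eta_i$ is $\big(\bigoplus_{j\to i}\varepsilon_j\big)\oplus\mathrm{id}$, and $\varepsilon_i$ is $\eta_i$ followed by $\mathcal H_i\to\mathcal E_i$. Note that $\eta_i$ is already defined on $F_{i-1}$.

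Let $\Theta=\bigoplus_i\operatorname{Hom}(k^{d_i},L_i)$. Each $\theta\in\Theta$ gives a section
$$\sigma_\theta=\big(\varepsilon_i\theta_i|_{\mathcal S_i'}\big)_i$$
of $\mathcal B$. These sections generate $\mathcal B$, because the $\varepsilon_i$ are surjective.

**Theorem 2.** *Let $f:Z\to F$ be a morphism from an irreducible projective variety. For general $\theta\in\Theta$, let $W\subseteq Z\times P$ be the zero scheme of the pullback of $\sigma_\theta$, and let $q:W\to P$ be the projection. Then:*

1. *$W$ is irreducible and maps birationally to $Z$.*
2. *If $f$ is injective on a dense open set, then so is $q$.*
3. *If $f_*[\mathcal O_Z]=\sum_{\mu\subseteq R} a_\mu w_\mu$, then $q_*[\mathcal O_W]=\sum_{\mu\subseteq R} a_\mu[\mathcal O_{X^\mu}]$.*
4. *If $Z$ is smooth and $\operatorname{char}k=0$, then $W$ is smooth.*

*Proof.* The universal zero scheme $\mathcal W\subseteq Z\times P\times\Theta$ is the kernel of the surjection $\Theta\otimes\mathcal O\to\mathcal B$ over $Z\times P$. It is a vector bundle over $Z\times P$, so it is irreducible of dimension $\dim Z+\dim\Theta$. Generic smoothness of $\mathcal W\to\Theta$ gives part 4.

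Consider the open subset of $Z\times\Theta$ on which every $\eta_i\theta_i:k^{d_i}\to\mathcal H_i$ is an isomorphism. It is nonempty, since $\eta_i$ is surjective and $\mathcal H_i$ has rank $d_i$. Over this subset, the equations of $\mathcal W$ say exactly that
$$\eta_i\theta_i(\mathcal S_i')=\mathcal S_i\quad\text{for all }i. \tag{3}$$
Hence its preimage $\mathcal W^\circ\subseteq\mathcal W$ maps isomorphically onto it.

For general $\theta$, the fiber $W^\circ$ of $\mathcal W^\circ$ is therefore isomorphic to a dense open subset of $Z$. Since $\mathcal W$ is irreducible, $\mathcal W\setminus\mathcal W^\circ$ has smaller dimension than $\mathcal W$. So $W\setminus W^\circ$ has dimension less than $\dim Z$. On the other hand, every component of $W$ has dimension at least $\dim Z+\dim P-\operatorname{rank}\mathcal B=\dim Z$. Thus $W^\circ$ is dense in $W$, which proves part 1.

Suppose two points of $W^\circ$ have the same image in $P$. If their images in $F_{i-1}$ agree, then $\eta_i$ is the same at both points, and (3) shows that their images in $F_i$ agree. By induction their images in $F$ agree. This proves part 2.

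The Koszul complex of the universal section resolves $\mathcal O_{\mathcal W}$, because $\mathcal W$ is a subbundle of a trivial bundle. By generic flatness of $\mathcal W\to\Theta$, it restricts to a resolution of $\mathcal O_W$ for general $\theta$. So $[\mathcal O_W]=\lambda_{-1}(\mathcal B^\vee)\cdot[\mathcal O_{Z\times P}]$. The projection formula and flat base change give $q_*[\mathcal O_W]=\Phi(f_*[\mathcal O_Z])$. Part 3 now follows from Lemma 1. ∎

## 4. Nonnegativity

From now on take $N_i\ge e_i$ for all $i$. Any given $\mu$ satisfies $\mu\subseteq R$ once $N$ is large.

The frame bundle of $(\mathcal E_1,\dots,\mathcal E_n)$ over $F(N)$ is
$$\widetilde F(N)=\Big\{(\phi,u)\in V\times\bigoplus_i\operatorname{Hom}(k^{N_i},E_i)\;:\;\operatorname{im}\phi_i+\operatorname{im}u_i=E_i\text{ for all }i\Big\}.$$
It is a Zariski locally trivial principal $\mathbb G$-bundle over $F(N)$. Its projection to $V$ is smooth and surjective.

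By a *$\mathbb G$-variety over $V$* we mean an irreducible $\mathbb G$-variety $Y$ with an equivariant projective morphism $f:Y\to V$ that admits a linearized relatively ample line bundle. Let $c_\mu(Y)$ be the coefficients of $f_*[\mathcal O_Y]$ in the expansion (1). Put
$$Y(N)=\big(Y\times_V\widetilde F(N)\big)/\mathbb G,\qquad f_N:Y(N)\to F(N).$$
The fiber product is a dense open subset of the product of $Y$ with an affine space. Hence $Y(N)$ is an irreducible projective variety, smooth if $Y$ is, and
$$\dim F(N)-\dim Y(N)=\dim V-\dim Y.$$
If $f$ is birational onto its image, so is $f_N$.

**Lemma 3.** *In $K(F(N))$ we have $f_{N*}[\mathcal O_{Y(N)}]=\sum_{\mu\subseteq R}c_\mu(Y)\,w_\mu$.*

*Proof.* Pullback to $\widetilde F(N)$ followed by descent is a ring homomorphism $K_{\mathbb G}(V)\to K(F(N))$ sending $E_i$ to $\mathcal E_i$. By flat base change it sends $f_*[\mathcal O_Y]$ to $f_{N*}[\mathcal O_{Y(N)}]$.

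It may be applied to (1) term by term. Indeed, pullback to the fiber product of the full flag bundles of the $\mathcal E_i$ is injective on K-theory, and there all $x_{ij}$ become nilpotent. Finally, $w_\mu=0$ unless $\mu\subseteq R$. ∎

**Proof of Theorem A(1).** Apply Theorem 2 to $Z=\Omega(N)\subseteq F(N)$. By Lemma 3,
$$q_*[\mathcal O_W]=\sum_{\mu\subseteq R}c_\mu(\Omega)[\mathcal O_{X^\mu}],\qquad \dim W=\dim P-c.$$
The associated graded group of $K(P)$, filtered by codimension of support, is the Chow group of $P$. Taking the part in codimension $c$ gives
$$q_*[W]=\sum_{\mu\subseteq R,\ |\mu|=c}c_\mu(\Omega)[X^\mu].$$
This cycle is effective. By Kleiman's theorem, in any characteristic, it meets general translates of the dual Schubert varieties properly. So its Schubert coefficients are nonnegative. Now let $N$ grow. ∎

## 5. Alternating signs and finiteness

In characteristic zero we may take $k=\mathbb C$, by the Lefschetz principle.

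We use the following result of Brasselet, Schürmann and Yokura [BrSY]. For each variety $X$ there is a homomorphism $mC_0$ from the Grothendieck group $K_0(\mathrm{Var}/X)$ of varieties over $X$ to the Grothendieck group of coherent sheaves on $X$. It commutes with proper pushforward. It sends $[\mathrm{id}_X]$ to $[\mathcal O_X]$ if $X$ is Du Bois, and in particular if $X$ has rational singularities.

Taking $X$ to be a point gives an integer invariant $\chi_0$ of varieties, additive over stratifications. It has three properties that we need.

- If $T$ is projective with rational singularities, then $\chi_0(T)=\chi(\mathcal O_T)$.
- For every $T$, $\chi_0(T\times\mathbb A^1)=0$. It suffices to check this for smooth projective $T$, where $\chi(\mathcal O_{T\times\mathbb P^1})=\chi(\mathcal O_T)$.
- If $D$ is a simple normal crossings divisor in a smooth projective $T$, then $\chi_0(T\setminus D)=\chi(\mathcal O_T(-D))$, by inclusion–exclusion.

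Let $C_\mu\cong\mathbb A^{|\mu|}$ be the Schubert cells of $P$ with respect to general flags. Index them so that the closure $X_\mu$ of $C_\mu$ is dual to $X^\mu$. Part 2 of the next lemma is Brion's theorem [Br1], in its version for resolutions. We include a proof because we also need part 1.

**Lemma 4.** *Let $W$ be a smooth irreducible projective complex variety and $q:W\to P$ a morphism. Write $q_*[\mathcal O_W]=\sum a_\mu[\mathcal O_{X^\mu}]$, and put $c=\dim P-\dim W$ and $U_\mu=q^{-1}(C_\mu)$.*

1. *We have $a_\mu=\chi_0(U_\mu)$.*
2. *If $q$ is injective on a dense open set, then $(-1)^{|\mu|-c}a_\mu\ge0$.*

*Proof.* Let $H=\prod GL_{d_i}$. The map $H\times W\to P$ given by $(h,w)\mapsto h^{-1}q(w)$ is smooth. Schubert varieties have rational singularities, so their preimages in $H\times W$ do too. So do the general fibers of these preimages over $H$ [Br1, Lemma 3]. Thus, for general flags, $q^{-1}(X_\nu)$ has rational singularities. Generic flatness over $H$ also gives $[\mathcal O_{q^{-1}(X_\nu)}]=q^*[\mathcal O_{X_\nu}]$.

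The number $\chi([\mathcal O_{X^\mu}]\cdot[\mathcal O_{X_\nu}])$ is $1$ if $\mu\subseteq\nu$ and $0$ otherwise [Br2, §3.4]. By the projection formula,
$$\sum_{\mu\subseteq\nu}a_\mu=\chi(\mathcal O_{q^{-1}(X_\nu)})=\chi_0\big(q^{-1}(X_\nu)\big)=\sum_{\mu\subseteq\nu}\chi_0(U_\mu).$$
Induction on $\nu$ proves part 1.

For part 2, Kleiman's theorem shows that $U_\mu$ is empty or smooth of pure dimension $\delta=|\mu|-c$. Applied to the complement of the open set where $q$ is injective, it shows that every component $U$ of $U_\mu$ meets that open set. So $U\to C_\mu\cong\mathbb A^{|\mu|}$ is proper and generically injective.

If $\delta=0$, then $\chi_0(U)=1$. Otherwise choose a smooth projective compactification $\overline U$, with simple normal crossings boundary $D$, on which the map extends to $\overline U\to\mathbb P^{|\mu|}$. The pullback $A$ of the hyperplane at infinity is nef and big. By properness its support is exactly $D$, so $D=\lceil tA\rceil$ for small rational $t>0$. The Kawamata–Viehweg theorem gives $H^j(\overline U,\omega_{\overline U}(D))=0$ for $j>0$. By Serre duality,
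$$(-1)^\delta\chi_0(U)=(-1)^\delta\chi(\mathcal O_{\overline U}(-D))=h^0\big(\overline U,\omega_{\overline U}(D)\big)\ge0.$$
Summing over the components proves part 2. ∎

**Proposition 5.** *Let $f:Y\to V$ be a smooth complex $\mathbb G$-variety over $V$.*

1. *If $f$ is birational onto its image, which has codimension $c$, then $(-1)^{|\mu|-c}c_\mu(Y)\ge0$.*
2. *For any $f$, we have $c_\mu(Y)=0$ when $|\mu|>\dim V$.*

*Proof.* Choose $N$ with $\mu\subseteq R$, and apply Theorem 2 to $Z=Y(N)$. Lemmas 3 and 4 give part 1. They also give $c_\mu(Y)=\chi_0(U_\mu)$.

To prove part 2 we construct a map $U_\mu\to Y(e)$ whose nonempty fibers are affine spaces. Here $Y(e)$ is formed using $e=(e_1,\dots,e_n)$ in place of $N$.

Using reduced row echelon forms in bases adapted to the flags, identify $C_\mu$ with an affine-linear subspace of $\bigoplus_i\operatorname{Hom}(\mathbb C^{d_i},\mathbb C^{e_i})$. A point $b=(b_i)$ of it consists of surjections, and $\mathcal S_i'=\ker b_i$ at that point.

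On $\widetilde F(N)$, the map $\varepsilon_i:L_i\to E_i$ is given by the recursion
$$\varepsilon_i(\phi,u)=\Big(\phi_i\circ\bigoplus_{j\to i}\varepsilon_j(\phi,u),\;\;u_i\Big).$$
This formula makes sense for all $(\phi,u)$, and *it is linear in $u$ for fixed $\phi$*.

A point of $U_\mu$ is the $\mathbb G$-orbit of a triple $(y,u,b)$ such that $(f(y),u)\in\widetilde F(N)$, $b\in C_\mu$, and $\varepsilon_i\theta_i$ vanishes on $\ker b_i$ for all $i$. The last condition means that
$$\varepsilon_i(f(y),u)\,\theta_i=g_ib_i\qquad(1\le i\le n) \tag{4}$$
for maps $g_i:\mathbb C^{e_i}\to E_i$. These maps are unique and depend regularly on the triple.

Let $(y,g,u,b)$ be any solution of (4) with $b\in C_\mu$, and put $\phi=f(y)$. Since $\theta$ is general, the component $\theta_i'':\mathbb C^{d_i}\to\mathbb C^{N_i}$ of $\theta_i$ is surjective. Modulo $\operatorname{im}\phi_i$, equation (4) reads $u_i\theta_i''\equiv g_ib_i$. Therefore
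$$\operatorname{im}\phi_i+\operatorname{im}u_i=\operatorname{im}\phi_i+\operatorname{im}g_i.$$
So, given (4), the open condition $(\phi,u)\in\widetilde F(N)$ is equivalent to $(\phi,g)\in\widetilde F(e)$. The latter condition does not involve $u$ or $b$.

We obtain a morphism $U_\mu\to Y(e)$ sending $(y,u,b)$ to $(y,g)$. Over an open subset of $Y(e)$ that trivializes the principal $\mathbb G$-bundle, $U_\mu$ is the full solution set of (4) in the unknowns $(u,b)$. This is a system of affine-linear equations with regular coefficients. It has
$$\sum_ie_id_i=\dim V+\sum_ie_iN_i\ \text{ equations}\qquad\text{and}\qquad|\mu|+\sum_ie_iN_i\ \text{ unknowns}.$$

Stratify the base by the vanishing of the minors of the augmented matrix. This decomposes $U_\mu$ into finitely many pieces $T\times\mathbb A^s$ with $s\ge|\mu|-\dim V$. If $|\mu|>\dim V$, every piece has $\chi_0=0$, so $c_\mu(Y)=0$. ∎

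**Proof of Theorem A(2).** Take an equivariant projective resolution $f:Y\to\Omega$. Rational singularities give $f_*[\mathcal O_Y]=[\mathcal O_\Omega]$. Apply Proposition 5(1). ∎

**Proof of Theorem A(3).** There are finitely many smooth $\mathbb G$-varieties $Y_j$ over $V$ and integers $t_j$, independent of $N$, such that
$$[\Omega(N)]=\sum_jt_j[Y_j(N)]\quad\text{in }K_0(\mathrm{Var}/F(N)).$$
In fact this holds for every $\mathbb G$-variety over $V$, by induction on dimension. An equivariant resolution is an isomorphism outside invariant closed subsets of smaller dimension. Since $\mathbb G$ is connected, inclusion–exclusion writes the classes of these subsets as integer combinations of classes of irreducible invariant closed subvarieties.

Locally, $\Omega(N)\times\mathbb G$ is an open subset of the product of $\Omega$ with an affine space. Hence $\Omega(N)$ is Du Bois. Applying $mC_0$ and Lemmas 1 and 3 gives $c_\mu(\Omega)=\sum_jt_jc_\mu(Y_j)$ for $\mu\subseteq R$, and hence for all $\mu$. Proposition 5(2) now gives the vanishing.

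Finally, (G2) shows that $[\mathcal O_{\{0\}}]=\prod_iG_{(m_i^{e_i})}(E_i-M_i)$. This term has $|\mu|=\dim V$. ∎

**Proof of Theorem A(4).** For a Dynkin quiver, $\Omega$ is an orbit closure, labeled by a multiset of positive roots. Reineke [Re, §2] constructs, over any field, a resolution
$$f:Y=\mathbb G\times^{H}V_0\to\Omega.$$
Here $H$ is the stabilizer of a graded flag, and $V_0\subseteq V$ is the space of representations preserving that flag. The type of the flag is determined by root data and does not depend on $k$.

By the Koszul resolution, $f_*[\mathcal O_Y]$ is the equivariant Euler characteristic of $\lambda_{-1}((V/V_0)^\vee)$ on $\mathbb G/H$. Its character is independent of $k$, by torus localization. So is $\dim Y$. Hence both conclusions of Proposition 5 hold for this $Y$ over every $k$.

If $\Omega$ has rational singularities, every resolution satisfies $Rf_*\mathcal O_Y=\mathcal O_\Omega$, in any characteristic [CR, Theorem 1]. Thus $c_\mu(\Omega)=c_\mu(Y)$. ∎

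## 6. Counterexamples

### 6.1. A normal hypersurface with infinitely many coefficients

Let $Q$ have three arrows $1\to2$, and let $e=(1,1)$. Then $V=k^3$ and $\mathbb G$ acts by scalars. Let $\Omega$ be the cone over a smooth plane quartic. It is a normal hypersurface and a quiver cycle.

Put $x=1-[E_1]^{-1}$, $y=1-[E_2]^{-1}$ and $t=(1-y)/(1-x)$. Then $[\mathcal O_\Omega]=1-t^4$. Since $G_{(j)}(E_1)=x^j$, a finite expansion would have the form
$$1-t^4=\sum_lb_l(x)\,G_{(l)}(E_2-M_2),$$
with finitely many nonzero polynomials $b_l$.

By (G1), $G_{(l)}(E_2-M_2)$ has degree at most $l$ in $y$. For $l\ge3$ it equals $(1-t)^3y^{l-3}$ by (G2), so its coefficient of $y^l$ is $(1-x)^{-3}$. Comparing top degrees in $y$ gives $b_l=0$ for $l>4$, and then $b_4=-(1-x)^{-1}$. This is not a polynomial, so (a) fails.

### 6.2. An orbit closure with infinitely many coefficients

Work over $\mathbb C$. Let $Q$ have eight arrows $1\to2$, and let $e=(3,3)$. Let $\Omega$ be the closure of the orbit of $(\phi_1,\dots,\phi_8)$, where the $\phi_a$ form a basis of $\mathfrak{sl}_3$.

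View $T=\operatorname{Hom}(\mathbb C^3,E_2)\otimes\operatorname{Hom}(E_1,\mathbb C^3)$ as a space of $9\times9$ matrices. Let $\Sigma\subset T$ be the cone of matrices of rank at most one. Identify $T$ with $\operatorname{Hom}(\mathfrak{gl}_3,\operatorname{Hom}(E_1,E_2))$ by sending $h\otimes g$ to the map $X\mapsto hXg$. Restriction to $\mathfrak{sl}_3$ is an equivariant linear surjection $\rho:T\to V$.

The kernel of $\rho$ consists of the maps $X\mapsto\operatorname{tr}(X)B$. As a $9\times9$ matrix, such a map is the Kronecker product $I_3\otimes B$, of rank $3\operatorname{rank}B$. So $\mathbb P(\ker\rho)$ misses the secant variety of the Segre variety $\mathbb P(\Sigma)$, which consists of the matrices of rank at most two. It follows that $\rho|_\Sigma$ is finite, has image $\Omega$, and is an isomorphism onto $\Omega$ away from the origin.

Hence $C=\mathbb C[\Sigma]/\mathbb C[\Omega]$ is finite-dimensional. Its part of degree one has dimension $81-72=9$. In $R(\mathbb G)$,
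$$[\mathcal O_\Omega]=\rho_*[\mathcal O_\Sigma]-[C]\,\lambda_{-1}(M_2\otimes E_2^\vee).$$
The cone $\Sigma$ has rational singularities. So the first term has a finite expansion, by Proposition 5(2) applied to the blow-up of the vertex of $\Sigma$.

The character of $C$ involves negative powers of the $1-x_{1j}$, so it is not a polynomial in the $x_{ij}$. Its expansion $[C]=\sum b_{\lambda\nu}G_\lambda(E_1)G_\nu(E_2)$ is therefore infinite. By (G2),
$$[C]\,\lambda_{-1}(M_2\otimes E_2^\vee)=\sum b_{\lambda\nu}\,G_\lambda(E_1)\,G_{(24^3)+\nu}(E_2-M_2).$$
Thus $\Omega$ has infinitely many nonzero quiver coefficients. Together with §6.1, this proves Theorem B(1). ∎

### 6.3. Wrong signs in characteristic $p$

Let $\operatorname{char}k=p>0$ and $m=p+2$. Let $Q$ have $m$ arrows $1\to2$ and $m$ arrows $1\to3$, and let $e=(1,2,1)$. A point of $V$ is a $2\times m$ matrix with rows $v_1,v_2$, together with a row vector $a\in k^m$. Let $\Omega$ be the subscheme defined by
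$$f_j=\sum_{l=1}^m v_{jl}^{\,p}\,a_l=0\qquad(j=1,2).$$
The span of $f_1,f_2$ is $\mathbb G$-stable, because Frobenius is additive. Frobenius-twisted incidence relations of this kind are a known source of counterexamples to Kodaira vanishing [LR].

**Step 1: $\Omega$ is a variety with rational singularities.** Let $T$ be the variety of tuples $(v_1,v_2,A_1,A_2)$, where $A_1\subset A_2\subset k^m$, $\dim A_j=j$ and $v_j\in A_j$. The map $T\to k^m\times k^m$ is a composite of two blow-ups with smooth centers. The first center is $\{v_1=0\}$, of codimension $p+2$. The second is $\{v_2\in A_1\}$, of codimension $p+1$.

Let $D_1,D_2$ be the pullbacks to $T$ of the exceptional divisors. The sections $v_1$ and $v_2\bmod A_1$ identify $A_1$ with $\mathcal O(D_1)$ and $A_2/A_1$ with $\mathcal O(D_2)$.

For the blow-up of a smooth center of codimension $s$, with exceptional divisor $D$, the derived pushforward of $\mathcal O(bD)$ is $\mathcal O$ when $0\le b<s$. This holds because $\mathcal O(-1),\dots,\mathcal O(1-s)$ have no cohomology on $\mathbb P^{s-1}$. Hence, for $\pi:T\times k^m\to V$, the natural map
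$$\mathcal O_V\to R\pi_*\mathcal O(b_1D_1+b_2D_2)\quad\text{is an isomorphism for }0\le b_1,b_2\le p. \tag{5}$$

Let $\mathcal A\subset\mathcal O^m$ be the Frobenius pullback of $A_2$. It is an extension of $\mathcal O(pD_2)$ by $\mathcal O(pD_1)$. Let $Y\subset T\times k^m$ be the zero scheme of $a:\mathcal A\to\mathcal O$. Then $Y$ is a vector bundle over $T$, so it is smooth and irreducible. The Koszul complex $\Lambda^2\mathcal A\to\mathcal A\to\mathcal O$ resolves $\mathcal O_Y$.

The vectors $(v_{jl}^{\,p})_l$ define a map $\mathcal O^2\to\mathcal A$. It respects the evident filtrations and induces the canonical sections of $\mathcal O(pD_1)$ and $\mathcal O(pD_2)$. It gives a map from the pullback of the Koszul complex $K(f_1,f_2)$ to the Koszul complex of $Y$. By (5), each induced map $\Lambda^j\mathcal O_V^2\to R\pi_*\Lambda^j\mathcal A$ is an isomorphism. Therefore
$$K(f_1,f_2)\;\xrightarrow{\ \sim\ }\;R\pi_*\mathcal O_Y.$$

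The left side lies in cohomological degrees $\le0$ and the right side in degrees $\ge0$. So $K(f_1,f_2)$ resolves $\mathcal O_\Omega$, and $R\pi_*\mathcal O_Y=\mathcal O_\Omega$. In particular $\Omega$ is an integral normal complete intersection of codimension two.

The map $Y\to\Omega$ is an isomorphism where $v_1,v_2$ are independent, so it is a resolution. Since $\Omega$ is Cohen–Macaulay, Grothendieck duality gives $R\pi_*\omega_Y=\omega_\Omega$. Thus $\Omega$ has rational singularities.

**Step 2: a coefficient with the wrong sign.** Write $x_j=x_{2j}$. The Koszul resolution gives
$$[\mathcal O_\Omega]=\prod_{j=1}^2\Big(1-(1-x_j)^p\,[E_1]^{p+1}[E_3]^{-1}\Big).$$
Set $[E_1]=[E_3]=1$ in (1), and write $\gamma_\lambda=c_{(\emptyset,\lambda,\emptyset)}(\Omega)$. Then
$$\sum_\lambda\gamma_\lambda\,G_\lambda(x_1,x_2)=h(x_1)h(x_2),\qquad h(x)=1-(1-x)^p=\sum_jh_jx^j.$$

In two variables $G_{(r,s)}=s_{(r,s)}-s_{(r,s+1)}$, where $s_{(r,r+1)}=0$. So $s_{(r,j)}=\sum_{s=j}^rG_{(r,s)}$. The coefficient of $s_{(r,j)}$ in $h(x_1)h(x_2)$ is $h_rh_j-h_{r+1}h_{j-1}$. With $H_s=\sum_{j\le s}h_j$, we get
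$$\gamma_{(r,s)}=h_rH_s-h_{r+1}H_{s-1}.$$

Note that $H_p=h(1)=1$.

- If $p=2$, then $h_2=-1$ and $h_3=0$, so $\gamma_{(2,2)}=-1$.
- If $p$ is odd, then $h_p=1$ and $h_{p-1}=-p$. Thus $H_{p-1}=0$ and $H_{p-2}=p$, so $\gamma_{(p-1,p-1)}=-p$.

In both cases $|\lambda|-\operatorname{codim}\Omega$ is even and the coefficient is negative. This proves Theorem B(2). ∎

**Remark.** Brion [Br1, Introduction] left open whether his theorem extends to positive characteristic. It does not. The locus in $Gr(2,p+2)\times\mathbb P^{p+1}$ where $a$ vanishes on $\mathcal A$ is a projective bundle over the Grassmannian, hence smooth. By the same Koszul computation, the negative numbers above are among its Schubert coefficients.
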